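\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\div}{\operatorname{div}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{From Newton's second law to Euler's equations\\ at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At positive temperature, the hydrodynamic limit from particles to the Euler equations has been proved after adding noise to the dynamics. We show that for a planar gas with a repulsive Kac potential, the noise can be replaced by an explicit, arbitrarily weak, Hamiltonian pair force of Lorentz type. We obtain the full compressible Euler system, without any ergodic hypothesis. The error bound is uniform in the size of the system, so the macroscopic limit may be taken before the Kac limit. As in the theorem of Olla, Varadhan and Yau, the kinetic energy is modified at high momenta; we remove this modification under a power-law scaling, for prepared data. We also derive the incompressible Euler equations from extended Coulomb charges in a uniform magnetic field, at any fixed temperature and for any coupling that tends to zero.
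\end{abstract}

\section{Introduction and main results}

Let $N$ identical particles move by Newton's second law under pair forces whose range is much smaller than the size of the system. Their density, mean velocity and temperature are expected to solve the Euler equations. The conservation laws hold exactly at the level of the particles, and the difficulty is to close them: one has to show that the stress is isotropic and that the heat flux vanishes. This problem goes back to Morrey \cite{Mo}; see \cite{PS} for a recent account.

One way around it is to start from \emph{monokinetic} data, for which there is no thermal motion. Oelschl\"ager \cite{Oe} obtained in this way a barotropic fluid from moderately interacting particles. Han-Kwan and Iacobelli \cite{HKI}, using the modulated energies of Brenier \cite{Br} and Serfaty \cite{Se}, obtained the incompressible Euler equations from Coulomb particles in a supercritical mean-field limit and in a gyrokinetic limit. Their results were sharpened and extended in \cite{Ro,RS,BCY}, always for monokinetic data.

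At positive temperature, mean-field limits lead to kinetic equations instead; see \cite{GPI} for a quasineutral version, and \cite{DJ,HL} for point charges. Fluid equations have been reached by two routes, apart from integrable models such as hard rods \cite{BDS}. Olla, Varadhan and Yau \cite{OVY} proved the hydrodynamic limit at fixed density for particles with bounded velocities and a weak conservative \emph{noise}, which supplies the missing ergodicity. Deng, Hani and Ma \cite{DHM} treated deterministic hard spheres by passing through the Boltzmann equation. There the ratio of the macroscopic length to the mean free path is limited by an iterated logarithm of $N$.

We use a different mechanism. In the plane, a force which makes the velocities turn around their local mean averages out both the traceless stress and the heat flux. This closure is familiar in plasma physics since Chew, Goldberger and Low \cite{CGL}. We show that it can be justified for the $N$-body dynamics on the whole hydrodynamic time scale, even when this is far longer than the time on which a Vlasov equation is expected to describe the particles. We consider two systems on $\T^2=\R^2/\mathbb Z^2$:
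\begin{enumerate}
\item[(i)] a \textbf{gas with short-range forces}, in which the rotation comes from a weak pair interaction that conserves momentum and energy;
\item[(ii)] a \textbf{magnetized plasma}, in which it comes from a uniform external field.
\end{enumerate}

Throughout, $\chi\ge0$ is a smooth radial function supported in the unit disc, with $\int\chi=1$, and $V=\chi*\chi$. For $0<\eps\le1/10$ we write $\chi_\eps=\eps^{-2}\chi(\cdot/\eps)$ and $V_\eps=\chi_\eps*\chi_\eps$, viewed as functions on $\T^2$. We put $v^\perp=(-v_2,v_1)$ and
\[
n=N\eps^2 .
\]
Thus $n$ is the order of the number of particles in a disc of radius $\eps$. We always assume $n\geq1$.

\subsection{The hydrodynamic limit of a gas with a weak gyroscopic interaction}

Given a kinetic energy $\omega(p)$ and a number $b$, consider
\begin{equation}\label{ode}
\left\{
\begin{aligned}
\dot x_i&=v_i:=\na\omega(p_i),\\
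\dot p_i&=\frac1N\sum_{j\ne i}\Big(-\na V_\eps(x_i-x_j)+\frac b\eps\,V_\eps(x_i-x_j)\,(v_i-v_j)^\perp\Big).
\end{aligned}
\right.
\end{equation}
In the microscopic variables $y=x/\eps$ and $t/\eps$, the pair force is $n^{-1}\big(-\na V+bV(v_i-v_j)^\perp\big)$ and the density is $n$. Hence $N\to\infty$ at fixed $n$, $b$ and $\omega$ is the usual hydrodynamic limit, while $n\to\infty$ is the Kac limit.

The flow is global. It preserves the Lebesgue measure, the momentum $\sum p_i$ and the energy $\sum\omega(p_i)+\frac1{2N}\sum_{i\neq j} V_\eps(x_i-x_j)$. It is Hamiltonian: in the plane, if $\mathcal A$ is odd and $\operatorname{curl}\mathcal A=V$, the microscopic equations are generated by
\[
\sum_i\omega\Big(\pi_i+\frac bn\sum_{j}\mathcal A(y_i-y_j)\Big)+\frac1{2n}\sum_{i\ne j}V(y_i-y_j).
\]
For $\omega=|p|^2/2$ this is the classical version of the Hamiltonian of extended anyons \cite{LR}.

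The limit equations are those of a compressible gas with pressure $\rho\theta+\rho^2/2$:
\begin{equation}\label{euler}
\begin{gathered}
\pa_t\rho+\div(\rho u)=0,\qquad \pa_t\theta+u\cdot\na\theta+\theta\div u=0,\\
\rho(\pa_tu+u\cdot\na u)+\na\big(\rho\theta+\tfrac12\rho^2\big)=0 .
\end{gathered}
\end{equation}
Fix a $C^\infty$ solution on $[0,T]\times\T^2$ with $\rho,\theta>0$, and set
\[
\beta=1/\theta,\qquad \MM(t,x,p)=\frac{\rho\beta}{2\pi}\,e^{-\beta|p-u|^2/2}.
\]

As in \cite{OVY}, we first impose a speed limit. Fix a smooth nondecreasing function $a$ on $[0,\infty)$ with $a(s)=s$ for $s\le1$ and $a(s)\le\min(s,2)$, and let
\[
\omega_c(p)=c^2\int_0^{|p|/c}a(s)\,\dd s .
\]
Then $\omega_c(p)=|p|^2/2$ for $|p|\le c$. For $\omega=\omega_c$, the local equilibrium is the probability density
\[
M(t,x,p)=\frac1{Z(t)}\,\frac{\rho\beta}{2\pi}\,\exp\big(-\beta(\omega(p)-u\cdot p+\tfrac12|u|^2)\big).
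\]
Let $F_N(t)$ be the law of the particles and $\mu=\frac1N\sum_i\delta_{(x_i,p_i)}$ their empirical measure. We denote by $\rho_\nu$ the spatial marginal of a measure $\nu$. We use the modulated free energy
\begin{equation}\label{H}
H(t)=S(t)+\frac12\,\E\int_{\T^2}\beta\,|\chi_\eps*\rho_{\mu-M}|^2\,\dd x,
\qquad S(t)=\frac1N\int F_N\log\frac{F_N}{M^{\otimes N}} .
\end{equation}
Its first term is the relative entropy of Yau \cite{Ya}. The idea of adding a modulated energy to a relative entropy is taken from Bresch, Jabin and Wang \cite{BJW}.

\begin{thm}\label{thm1}
There are $b_0,C,\kappa>0$, depending only on $T$, the solution of \eqref{euler}, $\chi$ and $a$, with the following property. Let $0<b\le b_0$, $c\ge b^{-5}$ and $\omega=\omega_c$. Then, for every initial law, the solution of \eqref{ode} satisfies
\begin{equation}\label{main}
\sup_{t\in[0,T]}H(t)\le e^{Cbc^2}\Big(H(0)+\eps+\frac1n\Big)+e^{-\kappa c^2}.
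\end{equation}
In particular, if the particles are initially independent with law $M(0)$, and $c=b^{-5}$, then
\begin{equation}\label{order}
\lim_{b\to0}\ \limsup_{n\to\infty}\ \limsup_{N\to\infty}\ \sup_{t\in[0,T]}H(t)=0 .
\end{equation}
\end{thm}

\begin{rem}
(i) For $|g|\le1+\omega$, the entropy inequality gives $\E|\la\mu-M,g\ra|\le C(S^{1/2}+S+N^{-1/2})$. So the empirical densities of mass, momentum and kinetic energy converge to $\rho$, $\rho u$ and $\rho(|u|^2/2+\theta)$.

(ii) The order of limits in \eqref{order} is that of Lebowitz and Penrose \cite{LP}. For a given flow and tolerance, one can fix the microscopic Hamiltonian and the density so that the Euler equations hold within this tolerance for \emph{all} large $N$. We know of no earlier statement of this kind for a deterministic gas at positive temperature in dimension $d\ge2$.

(iii) No relation between $n\to\infty$ and $\eps\to0$ is needed. For fixed small $b$, let $\delta=H(0)+\eps+1/n$ tend to zero and choose $c^2=\kappa^{-1}\log(1/\delta)$. Then $H\le2\delta^{1-Cb/\kappa}$.

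(iv) The theorem does not settle Morrey's problem for potential forces alone. We need $b\neq0$, and we do not prove that the error vanishes at fixed $n$. The dimension matters too, since in $\R^3$ a rotation about a fixed axis leaves one component of the velocity unchanged.
\end{rem}

Under a power-law scaling, the speed limit can be removed. The system is then Galilean invariant, and \eqref{ode} is Newton's law in its usual form.

\begin{thm}\label{thm2}
Let $\omega=|p|^2/2$, fix $b\ne0$ and $0<\alpha<1/6$, and let $\eps=N^{-\alpha}$. For large $N$ there are probability densities $f^\eps(t)$ with
\[
|f^\eps-\MM|\le C\eps(1+|p|)^{C}\MM
\]
such that the following holds. If the particles are initially independent with law $f^\eps(0)$, then for every measurable $g(x,p)$ bounded by a polynomial in $|p|$,
\[
\sup_{t\in[0,T]}\mathbb P\big(|\la\mu(t)-f^\eps(t),g\ra|>\eps^2\big)\to0\qquad\text{as }N\to\infty.
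\]
In particular $\la\mu(t),g\ra=\la\MM(t),g\ra+O(\eps)$ with probability tending to one.
\end{thm}

\subsection{The supercritical mean-field limit of a hot magnetized plasma}

Let $G$ be the Green function of $\T^2$, with $-\Delta G=\delta_0-1$. We consider charges of shape $\chi_\eps$ in a uniform magnetic field:
\begin{equation}\label{ode2}
\dot x_i=v_i,\qquad \dot v_i=-\frac1{\eps^2N}\sum_{j\ne i}\na (V_\eps*G)(x_i-x_j)+\frac b\eps\,v_i^\perp .
\end{equation}
This combines the quasineutral and gyrokinetic regimes of \cite{HKI}; see \cite{GSR} for the Vlasov--Poisson equation in such a regime and \cite{BCY} for monokinetic particles. Here $\eps$ is the Debye length, $1/n$ is the coupling constant, and $b$ is the ratio of the cyclotron frequency to the plasma frequency.

Let $u=\na^\perp\Psi$ be a $C^\infty$ solution on $[0,T]\times\T^2$ of
\begin{equation}\label{ieuler}
\pa_tu+u\cdot\na u+\na P=0,\qquad\div u=0,
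\end{equation}
and let $\theta=1/\beta>0$ be a constant. For small $\eps$ we set
\[
\rho_\eps=1+b\eps\Delta\Psi-\eps^2\Delta P,\qquad M=\frac{\rho_\eps\beta}{2\pi}\,e^{-\beta|v-u|^2/2},
\]
and, with $S$ the relative entropy with respect to this $M$,
\[
\mathcal H(t)=S(t)+\frac\beta{2\eps^2}\,\E\int_{\T^2}|\na G*\chi_\eps*\rho_{\mu-M}|^2\,\dd x .
\]

\begin{thm}\label{thm3}
There are $C,\eps_0>0$, depending only on $T,u,\theta,\chi$, such that if $0<b\le1$, $\eps\le\eps_0$ and $\delta:=\mathcal H(0)+\eps+1/n\le1/2$, the solution of \eqref{ode2} satisfies
\[
\sup_{t\in[0,T]}\mathcal H(t)\le\delta\,\exp\Big(\frac Cb\sqrt{\log(1/\delta)}\Big).
\]
In particular, if $\delta\to0$ and $b\sqrt{\log(1/\delta)}\to\infty$, the empirical measure converges weakly, in probability, to the Maxwellian with density $1$, velocity $u(t,x)$ and temperature $\theta$.
\end{thm}

The coupling $1/n$ may tend to zero arbitrarily slowly. In contrast with \cite{HKI}, however, the charges are not points: their radius is of the order of the Debye length.

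The three theorems are proved in Sections \ref{s2}, \ref{s3} and \ref{s4}.

\subsection{On the size of the initial free energy}

In Theorem \ref{thm1}, independent particles with law $M(0)$ have $S(0)=0$ and
\[
\E|\chi_\eps*\rho_{\mu-M}|^2\le N^{-1}\|\chi_\eps\|_{L^2}^2\|\rho_M\|_{L^\infty}\le C/n .
\]
Hence $H(0)\le C/n$, and \eqref{order} follows from \eqref{main}.

In Theorem \ref{thm3}, independent particles give $\mathcal H(0)\le Cn^{-1}\|\na G*\chi_\eps\|_{L^2}^2\le Cn^{-1}\log(1/\eps)$. The dependence on $\eps$ disappears for locally neutral data. Cut $\T^2$ into vertical strips, and each strip into rectangles, so that the rectangles have diameter at most $C\eps$ and $\rho_\eps(0)$-masses $N_k/N$, with integers $n\le N_k\le Cn$. Condition $M(0)^{\otimes N}$ on having $N_k$ particles in the $k$-th rectangle for all $k$. By Stirling's formula this event has probability at least $\prod_k(e\sqrt{N_k})^{-1}$, so $S(0)\le Cn^{-1}\log(2n)$. Given the rectangle of each particle, $\mu-M$ is a sum of $N$ independent centered terms. The field energy is therefore at most $Cn^{-1}\eps^2\|\na^2G*\chi_\eps\|_{L^2}^2\le C/n$. Thus $\mathcal H(0)\le Cn^{-1}\log(2n)$.

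\section{Proof of Theorem \ref{thm1}}\label{s2}

We write $v=\na\omega(p)$ and $w=v-u(t,x)$. Brackets denote integration in $(x,p)$. Constants, including those in $O(\cdot)$, are independent of $N,\eps,b,c$. The first two steps will be used again in the next sections.

\paragraph{Step 1: the time derivative.}
For a signed measure $\nu$ on $\T^2\times\R^2$, let
\begin{gather*}
r_\nu(y)=\la\nu,\chi_\eps(x-y)\ra,\qquad J_\nu(y)=\la\nu,\chi_\eps(x-y)v\ra,\\
K_\nu(x,p)=\int\Big(-\na\chi_\eps(x-y)\,r_\nu(y)+\frac b\eps\chi_\eps(x-y)\big(r_\nu(y)v-J_\nu(y)\big)^\perp\Big)\dd y .
\end{gather*}
Since $\na V(0)=0$, we have $\dot p_i=K_\mu(x_i,p_i)$. Also $\div_pK_\nu=0$ and $\pa_tr_\mu=-\div J_\mu$.

We freeze $\beta$ and $\beta u$ at the point $y$:
\[
\beta(x)w=\big(\beta(y)v-(\beta u)(y)\big)+q_y,\qquad q_y=(\beta(x)-\beta(y))v-(\beta u)(x)+(\beta u)(y).
\]
For $|x-y|\le\eps$ we have $|q_y|\le C\eps(1+|v|)$. Insert this splitting in $\la\nu,\beta w\cdot K_\nu\ra$. With the frozen part, the gyroscopic force contributes
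\[
\frac b\eps\int\big(-\beta J_\nu^\perp\cdot J_\nu-\beta u\cdot(r_\nu J_\nu-J_\nu r_\nu)^\perp\big)\dd y=0,
\]
and the potential force contributes $\int r_\nu(\beta\div J_\nu-\beta u\cdot\na r_\nu)$. Therefore
\begin{equation}\label{comm}
\la\nu,\beta w\cdot K_\nu\ra-\int\beta r_\nu\div J_\nu+\frac12\int\pa_t\beta\, r_\nu^2=\mathcal Q(\nu),
\end{equation}
where
\begin{equation}\label{Q}
\begin{aligned}
\mathcal Q(\nu)={}&\frac12\int\big(\pa_t\beta+\div(\beta u)\big)r_\nu^2-\int r_\nu\la\nu,q_y\cdot\na\chi_\eps(x-y)\ra\,\dd y\\
&+\frac b\eps\int\Big(r_\nu\la\nu,\chi_\eps(x-y)v^\perp\cdot q_y\ra-J_\nu^\perp\cdot\la\nu,\chi_\eps(x-y)q_y\ra\Big)\dd y .
\end{aligned}
\end{equation}

Let now $f(t)$ be a smooth positive probability density, rapidly decaying in $p$. Put $\psi=-\log f$, $j_f=\int vf\,\dd p$, $\nu=\mu-f$ and
\[
\mathcal F=\la\mu,\psi\ra+\frac12\int\beta r_\nu^2 .
\]
An integration by parts gives $\la f,K_\nu\cdot\na_p\psi\ra=0$. Using $K_\mu=K_f+K_\nu$ and \eqref{comm}, we get, along every trajectory,
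\begin{equation}\label{dF}
\begin{aligned}
\frac{\dd\mathcal F}{\dd t}={}&\la\mu,(\pa_t+v\cdot\na_x+K_f\cdot\na_p)\psi\ra+\mathcal Q(\nu)\\
&+\la\nu,K_\nu\cdot(\na_p\psi-\beta w)\ra-\int\beta r_\nu\,\chi_\eps*(\pa_t\rho_f+\div j_f).
\end{aligned}
\end{equation}

\paragraph{Step 2: local fluctuations.}
A \emph{local family} is a measurable family of functions $g=(g_y(x,p))_{y\in\T^2}$ with $g_y=0$ for $|x-y|>\eps$. Vector-valued families are treated by components. We set
\[
X_g(y)=\eps^{-2}\la\mu-f,g_y\ra,\qquad \Phi_\ell(X)=\min(X^2,|X|/\ell),\qquad\Phi=\Phi_1 .
\]
Note that $r_\nu$ and $J_\nu$ are of the form $X_g$. We also put $m(y)=\eps^{-2}\mu(\{|x-y|\le\eps\})$.

\begin{lem}\label{lem}
\textup{(a)} Let $C_0,\ell\ge1$, and assume $\la f,|g_y|^k\ra\le C_0\eps^2k!\,\ell^{k-2}$ for all $y$ and all integers $k\ge2$. Then, with $\gamma=1/(256C_0)$,
\[
\int e^{\gamma n\Phi_\ell(X_g(y))}f^{\otimes N}\le9\sqrt N,\qquad
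\int e^{\gamma N\int\Phi_\ell(X_g)\dd y}f^{\otimes N}\le3\sqrt N\,e^{\eps^{-2}} .
\]
\textup{(b)} If $|g|\le1$ and $\rho_f\le C_0$, then $\int X_g^2\le C\int\Phi(X_g)+C\|\chi_\eps*r_\nu\|_{L^2}^2$, where $C$ depends only on $C_0$.
\end{lem}

\begin{proof}
(a) Replace $N\mu$ by a Poisson process of intensity $Nf$. It has exactly $N$ points with probability at least $1/(3\sqrt N)$, so this costs a factor $3\sqrt N$. For $|\lambda|\le1/(2\ell)$,
\[
\log\E e^{\lambda nX_g(y)}=N\la f,e^{\lambda g_y}-1-\lambda g_y\ra\le2C_0n\lambda^2 .
\]
Taking $|\lambda|=\min(s/(4C_0),1/(2\ell))$ gives $\mathbb P(|X_g(y)|\ge s)\le2e^{-n\Phi_\ell(s)/(8C_0)}$. Hence
\[
\E e^{16\gamma n\Phi_\ell(X_g(y))}\le3,
\]
which implies the first bound. Next choose an integer $q$ with $2\eps<1/q\le4\eps$. For each $y$, the $q^2$ variables $X_g(y+k/q)$, $k\in(\mathbb Z/q\mathbb Z)^2$, are independent. Moreover
\[
N\int\Phi_\ell(X_g)\,\dd y\le16n\int\sum_k\Phi_\ell(X_g(y+k/q))\,\dd y .
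\]
By Jensen's inequality in $y$, the Poisson exponential moment is at most $3^{q^2}\le e^{\eps^{-2}}$.

(b) We have $|X_g|\le m+C$ and $m(y)\le\eps^{-2}\int_{B(y,3\eps)}\chi_\eps*r_\mu\le C+Y(y)$, where
\[
Y(y)=\eps^{-2}\int_{B(y,3\eps)}|\chi_\eps*r_\nu| .
\]
If $Y\le1$, then $X_g^2\le C\Phi(X_g)$. Otherwise $X_g^2\le CY^2$. Young's inequality concludes.
\end{proof}

\paragraph{Step 3: the local equilibrium.}
From now on $f=M$ and $H(0)<\infty$. We take $b_0\le1$ small, so that $c$ is large and in particular $c\ge2+8\|u\|_\infty$. Then
\[
|v|\le\min(|p|,2c),\qquad\omega\ge\tfrac12\min(|p|^2,c|p|),\qquad|p|\le1+\omega,\qquad|u\cdot p|\le\tfrac12\omega+C .
\]
Thus $ZM\le Ce^{-2\kappa_0\omega}$ for some $\kappa_0>0$, and $ZM=\MM$ for $|p|\le c$. Let $\eta=e^{-\kappa_1c^2}$, with $\kappa_1>0$ small enough. Estimating the tails gives $Z=1+O(\eta)$ and $\rho_M=\rho+O(\eta)$ in $C^3_{t,x}$.

By Liouville's theorem $\int F_N\log F_N$ is constant. The mean energy is finite at time $0$ by the entropy inequality, and it is conserved. So all the expectations below are finite, and
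\begin{equation}\label{liouville}
H(t)-H(0)=\E\mathcal F(t)-\E\mathcal F(0).
\end{equation}
We use the entropy inequality in the form $\E Y\le S+N^{-1}\log\int e^{NY}M^{\otimes N}$. Set
\[
\mathcal E=H+\eps+1/n+\eta,
\]
and note that $N^{-1}\log(3\sqrt N)\le C\eps$. If $|g|\le1+\omega$, Lemma \ref{lem}(a) applies with $\ell$ a constant. Hence
\begin{align}
\E\int\Phi(X_g)&\le C\mathcal E\quad\text{if }|g|\le1+\omega,\label{e1}\\
\E\int X_g^2&\le C\mathcal E\quad\text{if }|g|\le1 .\label{e2}
\end{align}
Since $\la M,\exp(\kappa_0(1+\omega)\mathbf 1_{|p|\ge c/8})\ra\le1+C\eta$, we also have
\begin{equation}\label{e3}
\E\la\mu,(1+\omega)\mathbf 1_{|p|\ge c/8}\ra\le C\mathcal E .
\end{equation}

We now simplify \eqref{dF}. We have $\na_p\psi=\beta w$, so its third term vanishes and $j_M=\rho_Mu$. Its last term is then $O(\eta)$. As $V$ is even with integral one,
\begin{equation}\label{KM}
K_M=-\na\rho+\frac b\eps\rho_Mw^\perp+O(c\eps+\eta).
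\end{equation}
The large term is orthogonal to $\na_p\psi$. With $\mathcal D=\pa_t+v\cdot\na_x-\na\rho\cdot\na_p$, we obtain
\begin{equation}\label{dF2}
\frac{\dd\mathcal F}{\dd t}=\la\mu,\mathcal D\psi\ra+\mathcal Q(\nu)+O(c^2(\eps+\eta)),\qquad|\mathcal D\psi|\le Cc(1+\omega).
\end{equation}
For $v=p$, a direct computation using \eqref{euler} gives $\mathcal D\log\MM=A:=A_1+A_2$, where
\begin{equation}\label{A}
A_1=\big(\tfrac12\beta|w|^2-2\big)w\cdot\na\log\theta,\qquad A_2=\beta\big(w\otimes w-\tfrac12|w|^2I\big):\na u .
\end{equation}
Hence $\mathcal D\psi=-A+O(\eta)$ for $|p|\le c$. The quantity $\la\mu,A\ra$ is linear in $\nu$, so the entropy bounds it only by a square root. This is the term for which ergodicity is normally needed.

\paragraph{Step 4: the corrector.}
Let $\mathcal R=w^\perp\cdot\na_w$ be the generator of rotations. Since $\mathcal R^2A_k=-k^2A_k$, the polynomial
\[
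\varphi_0=-\mathcal R(A_1+\tfrac14A_2)\qquad\text{satisfies}\qquad\mathcal R\varphi_0=A .
\]
Moreover $\int w\,\varphi_0\,e^{-\beta|w|^2/2}\dd w=0$. For $A_2$ this is parity, and for $A_1$ it is the identity $\int_0^\infty(s-2)se^{-s}\dd s=0$.

Fix a smooth $\zeta$ with values in $[0,1]$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Write $\zeta_c=\zeta(|p-u|/c)$ and let
\[
\varphi=\zeta_c\,\varphi_0/\rho_M .
\]
On the support of $\zeta_c$ we have $v=p$, and $M$ is radial in $w$. Where $\zeta_c\neq1$ we have $|p|\ge c/8$. It follows that $\rho_Mw^\perp\cdot\na_p\varphi=\zeta_cA$ and
\begin{gather}
|\varphi|\le Cc(1+\omega),\qquad|\na_p\varphi|\le C(1+\omega),\qquad|\varphi|+c|\na_p\varphi|+|\na_{t,x}\varphi|\le Cc^3,\label{phi1}\\
\int Mw^\perp\cdot\na_p\varphi\,\dd p=0,\qquad\int M\na_p\varphi\,\dd p=\beta\int Mw\varphi\,\dd p=O(\eta).\label{phi2}
\end{gather}

The error $\eta$ is harmless only if the constant in Gronwall's lemma is a small multiple of $c^2$. To achieve this, we switch off the corrector where the gas is dense, measuring the density on a scale larger than $\eps$. Let $\Lambda=b^{-2}$. Let $\xi$ be the periodization of the probability density on $\R^2$ proportional to $\exp\big(-\sqrt{1+|x|^2/(\Lambda\eps)^2}\big)$, and put $s=\xi*r_\mu$. Since $|\na\xi|\le\xi/(\Lambda\eps)$, and $\xi\ge C^{-1}(\Lambda\eps)^{-2}$ on $B(0,2\eps)$,
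\begin{equation}\label{s}
|\na s|\le\frac s{\Lambda\eps},\qquad|\pa_ts|\le\frac{2cs}{\Lambda\eps},\qquad m\le C\Lambda^2s .
\end{equation}
In particular $s(x)<3s(y)$ when $|x-y|\le\eps$. Let $s_0=4\|\rho\|_\infty$, so that $s_0\geq 2\|\rho_M\|_\infty$. Fix a smooth $\sigma$ with values in $[0,1]$, equal to $1$ on $[0,3s_0]$ and to $0$ on $[4s_0,\infty)$. The corrector is
\[
\mathcal C=\frac\eps b\la\mu,\sigma(s)\varphi\ra,\qquad|\mathcal C|\le Cc^4\eps .
\]
We differentiate it along the flow and use \eqref{KM}, \eqref{phi1} and $1/b\le c$. The large part of $K_M$ produces $\la\mu,\sigma(s)\zeta_cA\ra$. Adding \eqref{dF2},
\begin{equation}\label{sum}
\begin{aligned}
\frac\dd{\dd t}(\mathcal F+\mathcal C)={}&\mathcal Q(\nu)+\la\mu,(1-\sigma(s)\zeta_c)\mathcal D\psi\ra+\frac\eps b\la\mu,\sigma'(s)\varphi\,(\pa_t+v\cdot\na)s\ra\\
&+\frac\eps b\la\mu,\sigma(s)K_\nu\cdot\na_p\varphi\ra+O(c^5(\eps+\eta))\\
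=:{}&I_1+I_2+I_3+I_4+O(c^5(\eps+\eta)).
\end{aligned}
\end{equation}

\paragraph{Step 5: the four terms.}
By \eqref{Q}, $I_1$ is a sum of integrals $\int X_gX_{g'}$ with bounded families. The product $\|g\|_\infty\|g'\|_\infty$ is $O(c)$ in the first line of \eqref{Q} and $O(bc^2)$ in the second. By \eqref{e2},
\begin{equation}\label{I1}
\E|I_1|\le C(c+bc^2)\mathcal E .
\end{equation}

Let $\Omega=\{y:s(y)>s_0\}$. On $\Omega$ we have $\xi*r_\nu\ge s_0/2$, so $|\Omega|\le C\|r_\nu\|_{L^2}^2$. Let $X_*$ be the field associated with the family $(1+\omega)\mathbf 1_{|x-y|\le\eps}$. As $|X|\le1+\Phi(X)$, \eqref{e1} gives
\begin{equation}\label{bad}
\E\int_\Omega(1+|X_*|)\,\dd y\le C\mathcal E .
\end{equation}
If $s(x)\ge3s_0$, the disc $B(x,\eps)$ lies in $\Omega$. Therefore
\[
\la\mu,(1+\omega)\mathbf 1_{s\ge3s_0}\ra\le C\int_\Omega(1+|X_*|)\,\dd y .
\]
Now $1-\sigma(s)\zeta_c\le\mathbf 1_{s\ge3s_0}+\mathbf 1_{|p|\ge c/8}$, and $\sigma'$ is supported in $[3s_0,4s_0]$. By \eqref{e3}, \eqref{dF2}, \eqref{phi1} and \eqref{s}, we deduce
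\begin{equation}\label{I23}
\E|I_2|\le Cc\,\mathcal E,\qquad\E|I_3|\le C\frac{c^2}{b\Lambda}\mathcal E .
\end{equation}

Finally, by the definition of $K_\nu$,
\begin{equation}\label{I4def}
I_4=\int\Big(r_\nu(y)\,\eps^{-2}\la\mu,\sigma(s)g_y\ra+J_\nu(y)\cdot\eps^{-2}\la\mu,\sigma(s)g'_y\ra\Big)\dd y,
\end{equation}
with
\[
g_y=\eps^2\Big(\chi_\eps(x-y)v^\perp-\frac\eps b\na\chi_\eps(x-y)\Big)\cdot\na_p\varphi,\qquad g'_y=\eps^2\chi_\eps(x-y)(\na_p\varphi)^\perp .
\]
By \eqref{phi1}, $|g|\le Cc(1+\omega)$ and $|g'|\le C(1+\omega)$. By \eqref{phi2}, the means $\eps^{-2}\la M,g_y\ra$ and $\eps^{-2}\la M,g_y'\ra$ are $O(c\eta)$. The integrand in \eqref{I4def} vanishes unless $s(y)\le12s_0$, and in that case \eqref{s} gives
\[
|r_\nu(y)|\le C\Lambda^2,\qquad|J_\nu(y)|\le Cc\Lambda^2 .
\]
On $\Omega$ the integrand is thus at most $Cc\Lambda^2(1+|X_*|)$, and we use \eqref{bad}. For $y\notin\Omega$ we have $\sigma(s)=1$ on $B(y,\eps)$, so the integrand equals
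\[
c\,r_\nu X_{g/c}+J_\nu\cdot X_{g'}+O(c\eta)(|r_\nu|+|J_\nu|).
\]
The last term has integral $O(c^2\eta)$. For the first two we use \eqref{e1} and the elementary inequality
\[
|XY|\le(1+|X|)\big(\Phi(X)+\Phi(Y)\big),
\]
with $X=r_\nu$ or a component of $J_\nu$. We get
\begin{equation}\label{I4}
\E|I_4|\le Cc\Lambda^2\mathcal E+Cc^2\eta .
\end{equation}

Since $\Lambda=b^{-2}$ and $c\ge b^{-5}$, each of $c$, $c^2/(b\Lambda)$ and $c\Lambda^2$ is at most $bc^2$. By \eqref{liouville}, \eqref{sum}, \eqref{I1}, \eqref{I23} and \eqref{I4},
\[
H(t)\le H(0)+Cc^5\Big(\eps+\frac1n+\eta\Big)+Cbc^2\int_0^tH .
\]
As $bc^2\ge c$, Gronwall's lemma gives $H(t)\le e^{Cbc^2}(H(0)+\eps+1/n+e^{-\kappa_1c^2})$. Choosing $b_0$ with $Cb_0\le\kappa_1/2$ proves \eqref{main}.\qed

\section{Proof of Theorem \ref{thm2}}\label{s3}

Here $v=p$, and constants may depend on $b$ and $\alpha$. We construct $f^\eps$ by a Hilbert expansion, as Caflisch \cite{Ca} did for the Boltzmann equation. We then use \eqref{dF} along trajectories and show that no particle becomes fast.

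\paragraph{Step 1: the approximate solution.}
Let $\mathcal V(f)=(\pa_t+v\cdot\na_x+K_f\cdot\na_v)f$. The operator $\Delta_\eps f=\eps^{-2}(V_\eps*_xf-f)$ is bounded from $C^{k+2}$ to $C^k$, uniformly in $\eps$. Put $\mathcal T=\pa_t+v\cdot\na_x$, $m_f=\int wf\,\dd v$ and
\[
B(f,g)=-\na\rho_f\cdot\na_vg,\qquad Q(f,g)=b(\rho_fw-m_f)^\perp\cdot\na_vg .
\]
Then
\[
\mathcal V(f)=\eps^{-1}Q(f,f)+\mathcal Tf+B(f,f)+\eps Q(\Delta_\eps f,f)+\eps^2B(\Delta_\eps f,f).
\]

Let $\mathcal P$ be the class of functions $q\MM$, where $q$ is a polynomial in $w$ whose coefficients are smooth in $(t,x)$. The coefficients may depend on $\eps$, but the degree and all $C^k$ norms are bounded. At each $(t,x)$ we use the product $(f,g)=\int fg/\MM\,\dd v$. Let $\mathcal K$ be spanned by the elements radial in $w$ and by $w_1\MM,w_2\MM$, and let $\Pi$ be the orthogonal projection on $\mathcal K$. Thus $\Pi g=0$ means that $g$ has zero angular mean and $m_g=0$. The operator
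\[
\mathcal Lg=Q(\MM,g)+Q(g,\MM)=b\rho\,\mathcal Rg+b\beta(m_g^\perp\cdot w)\MM
\]
vanishes on $\mathcal K$. On $\ker\Pi$ it equals $b\rho\mathcal R$, so it is invertible there, and its inverse preserves $\mathcal P$.

We seek $\tilde f=\sum_{k=0}^6\eps^kf_k$ with $f_0=\MM$ and $f_k\in\mathcal P$. We have $Q(\MM,\MM)=0$, and the coefficient of $\eps^k$ in $\mathcal V(\tilde f)$ is $\mathcal Lf_{k+1}+S_k$, where
\[
S_k=\mathcal Tf_k+\sum_{i+j=k}B(f_i,f_j)+\sum_{\substack{i+j=k+1\\ i,j\ge1}}Q(f_i,f_j)+\sum_{i+j=k-1}Q(\Delta_\eps f_i,f_j)+\sum_{i+j=k-2}B(\Delta_\eps f_i,f_j).
\]
By \eqref{A}, $S_0=A\MM$ and $\Pi S_0=0$. Suppose that $\Pi S_{k-1}=0$. We take $f_k=-\mathcal L^{-1}S_{k-1}+g$ with $g\in\mathcal K$ and $g(0)=0$, and we require $\Pi S_k=0$.

Note that $\Pi Q(g,g)=0$ for $g\in\mathcal K$. Indeed $Q(g,g)$ has zero momentum. It also has zero angular mean, because the non-radial part of $g$ is a multiple of $(m_g\cdot w)\MM$. The condition $\Pi S_k=0$ is therefore linear in $g$:
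\begin{equation}\label{lin}
\Pi\big(\mathcal Dg+B(g,\MM)+Q(g,f_*)+Q(f_*,g)\big)=\text{a known element of }\mathcal K .
\end{equation}
Here $f_*=-\mathcal L^{-1}S_0$ if $k=1$, and $f_*=f_1$ otherwise.

For large $D$, the left side preserves the subspace of $\mathcal K$ of degree at most $2D$. To see this, observe that $B(g,\MM)$, $Q(g,f_*)$ and the contribution of the non-radial part of $g$ have degree bounded independently of $D$. For radial $g=q\MM$ we have $\mathcal Dg=(Aq+\mathcal Dq)\MM$. Both $Aq$ and $Q(f_*,g)$ have zero angular mean, and the angular mean of $\mathcal Dq$ has degree at most $2D$.

So \eqref{lin} is a finite linear first-order system. Its spatial symbol in the direction $e$ is
\[
g\mapsto(u\cdot e)g+\Pi\big((w\cdot e)g\big)+\beta\rho_g(w\cdot e)\MM,
\]
which is symmetric for the product $(g,g')+\beta\rho_g\rho_{g'}$. The system is thus symmetrizable hyperbolic, and has a smooth solution on $[0,T]$ with bounds uniform in $\eps$. We do this for $k=1,\dots,5$ and set $f_6=-\mathcal L^{-1}S_5$. Then $\mathcal V(\tilde f)\in\eps^6\mathcal P$. The mass of $\tilde f$ is $1$ at $t=0$, and its time derivative is $O(\eps^6)$.

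Let $L=\log N$ and
\[
f=f^\eps=Z(t)^{-1}\Big(\MM+\zeta\big(|v|/(4L)\big)(\tilde f-\MM)\Big),
\]
where $Z$ normalizes the mass. For large $N$ this function is positive. The Gaussian tails beyond $L$ are smaller than every power of $\eps$, so $Z=1+O(\eps^6)$ in $C^1$. In the rest of this section $D$ is a large constant. With $\psi=-\log f$ we have the bound on $f-\MM$ in the statement, and
\begin{equation}\label{res}
\begin{gathered}
|\mathcal V(f)|\le C\eps^5L^Df\quad\text{for }|v|\le L,\qquad|\pa_t\rho_f+\div j_f|\le C\eps^6,\\
|\na_v\psi-\beta w|\le C\eps(1+|v|)^D .
\end{gathered}
\end{equation}

\paragraph{Step 2: fluctuations along the flow.}
Let
\[
R(t)=\la\mu(t),\psi(t)\ra-\la\mu(0),\psi(0)\ra,\qquad U=R+\frac12\int\beta r_\nu^2 .
\]
By \eqref{Q} and \eqref{res}, the second and third terms of \eqref{dF} are sums of integrals $\int X_gX_{g'}$. The families belong to a finite list, in which we include those of $r_\nu$ and $J_\nu$. They satisfy $|g|+\eps|\na_yg|\le C(1+|v|)^D$.

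We multiply each family by $\mathbf 1_{|v|\le L}$. As long as all speeds are at most $L$, this changes $X_g$ by $O(N^{-10})$, and
\begin{equation}\label{dU}
|U'|\le C\sum_g\int X_g^2+C\eps^5L^D .
\end{equation}
Lemma \ref{lem}(a) applies to the truncated families, with $C_0$ a constant and $\ell=CL^D$. By Liouville's theorem, for every function $Y\ge0$ of the configuration at time $t$,
\begin{equation}\label{tilt}
\E\big[e^{-NR(t)}Y\big]=\int Y\,f(t)^{\otimes N}.
\end{equation}
Fix a large constant $C_1$. By \eqref{tilt}, Lemma \ref{lem}(a) and Markov's inequality, for each $(t,y)$ the bounds
\begin{equation}\label{good}
\gamma\int\Phi_\ell(X_g)\le R+\frac{C_1}n,\qquad\gamma\,\Phi_\ell(X_g(y))\le\eps^{-2}\Big(R+\frac{C_1}n\Big)
\end{equation}
hold for all $g$ in the list, with probability at least $1-\exp(-\eps^{-2})$.

Call a time good if \eqref{good} holds outside a set of $y$ of measure $N^{-20}$. By Fubini's theorem and Markov's inequality, with probability tending to one the other times have total measure at most $N^{-20}$.

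Choose $0<\delta<\min(1,1/\alpha-6)$ and let $h=\eps^{4+\delta}$, so that $1/n+\eps^5L^D=o(h)$. Since $\E U(0)\le C/n$, we have $U(0)=o(h)$ in probability. Also $\max_i|v_i(0)|^2\le C\log N$ with probability tending to one. We work on the intersection of these events.

\paragraph{Step 3: the bootstrap.}
Let $\tau$ be the first time at which $U=h$ or some speed equals $L$, with $\tau=T$ if there is none. Each $X_g$ is $N$-Lipschitz in $y$. At a good time before $\tau$, the second bound in \eqref{good} and $R\le h$ therefore give
\begin{equation}\label{sup}
\|X_g\|_{L^\infty}\le C\sqrt h/\eps=C\eps^{1+\delta/2}<1/\ell .
\end{equation}
Hence $\Phi_\ell(X_g)=X_g^2$. By \eqref{dU} and the first bound in \eqref{good},
\[
U'\le C(U+C_1/n)+C\eps^5L^D .
\]
At all times before $\tau$ we have $|U|+|U'|\le CN$, so the remaining times are negligible. Gronwall's lemma gives $U\le h/2$ on $[0,\tau]$.

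Next, along the path of each particle,
\[
\frac\dd{\dd t}\psi(t,x_i,v_i)=-\frac{\mathcal V(f)}f+K_\nu\cdot\na_v\psi .
\]
By \eqref{res} and \eqref{sup}, this is $O(L^D\eps^{\delta/2})$ at good times before $\tau$. It is $O(N)$ at the other times. Since $\psi=\beta|w|^2/2+O(1)$, all speeds remain below $C\sqrt{\log N}<L$. Thus $\tau=T$, and
\[
\mathbb P\Big(\sup_{[0,T]}R\le h\ \text{ and }\ \sup_{[0,T]}\max_i|v_i|\le L\Big)\to1 .
\]

Finally let $g$ be as in the statement. On this event we may truncate $g$ at $|v|=L$, with a negligible error. By \eqref{tilt} and Hoeffding's inequality, for the truncated function,
\[
\mathbb P\big(R(t)\le h,\ |\la\nu(t),g\ra|>\eps^2/2\big)\le2\exp\big(Nh-N\eps^4L^{-C}\big).
\]
The right side tends to zero, which proves the theorem.\qed

\section{Proof of Theorem \ref{thm3}}\label{s4}

The scheme is that of Section \ref{s2}. There is no heat flux to remove and the rotation does not depend on the density, so no speed limit or density cutoff is needed. Let $\psi=-\log M$, $\nu=\mu-M$, $w=v-u$ and
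\[
e=-\eps^{-1}\na G*r_\nu,\qquad\mathcal F=\la\mu,\psi\ra+\frac\beta2\int|e|^2 .
\]
As before, $\mathcal H(t)-\mathcal H(0)=\E\mathcal F(t)-\E\mathcal F(0)$. Since $r_\nu=\eps\div e$, we have $\|\chi_\eps*r_\nu\|_{L^2}\le C\|e\|_{L^2}$. Lemma \ref{lem} and the entropy inequality then give
\begin{equation}\label{e4}
\E\int X_g^2\le C(\mathcal H+\eps+1/n)\qquad\text{if }|g|\le1 .
\end{equation}

Up to a constant, $\eps^{-2}G*\rho_\eps=P-b\Psi/\eps$. As $\na\Psi=-u^\perp$, the acceleration of a particle at $(x,v)$ is
\begin{equation}\label{acc}
\frac1\eps\chi_\eps*e+\frac b\eps w^\perp-\na P+O(\eps).
\end{equation}
Using \eqref{ieuler} and $\int wM\,\dd v=0$, and writing $A_2=\beta\,w\otimes w:\na u$, we find
\[
\frac\dd{\dd t}\la\mu,\psi\ra=-\la\mu,A_2\ra+\frac\beta\eps\la\nu,w\cdot\chi_\eps*e\ra+O(\eps)\la\mu,1+|v|\ra .
\]
With the bounded family $g_y=\eps\chi_\eps(x-y)(u(x)-u(y))$,
\[
\frac1\eps\la\nu,w\cdot\chi_\eps*e\ra=\frac1\eps\int e\cdot J_\nu-\int(e\cdot u)\div e-\int e\cdot X_g .
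\]
Since $e$ is a gradient and $\div u=0$, we have $-\int(e\cdot u)\div e=\int\na u:e\otimes e$. The vorticity $\Delta\Psi$ is transported by $u$, so $\pa_tr_\nu=-\div J_\nu+O(\eps^2)$. Consequently
\[
\frac\dd{\dd t}\,\frac12\int|e|^2=-\frac1\eps\int e\cdot J_\nu+O(\eps)\|e\|_{L^2}.
\]
The terms of order $1/\eps$ cancel, and we are left with
\begin{equation}\label{dF3}
\frac{\dd\mathcal F}{\dd t}=-\la\mu,A_2\ra+\beta\int\na u:e\otimes e-\beta\int e\cdot X_g+O(\eps)\big(\la\mu,1+|v|\ra+\|e\|_{L^2}\big).
\end{equation}

Let $c\ge1$ be a free parameter, and set
\[
\zeta_c=\zeta(|w|/c),\qquad\varphi=-\tfrac14\zeta_c\mathcal RA_2,\qquad\mathcal C=\frac\eps b\la\mu,\varphi\ra .
\]
Since $\div u=0$, we have $\mathcal R\varphi=\zeta_cA_2$. Moreover $|\varphi|\le Cc^2$, $|\na_v\varphi|\le Cc$ and $|(\pa_t+v\cdot\na_x)\varphi|\le Cc^3$. As $\varphi$ is even in $w$, $\int M\na_v\varphi\,\dd v=0$. By \eqref{acc},
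\begin{equation}\label{dC3}
\frac{\dd\mathcal C}{\dd t}=\la\mu,\zeta_cA_2\ra+\frac1b\int e\cdot X_{g'}+O(\eps c^3/b),\qquad g'_y=\eps^2\chi_\eps(x-y)\na_v\varphi=O(c).
\end{equation}
As for \eqref{e3}, the entropy inequality gives
\[
\E\la\mu,(1-\zeta_c)|A_2|\ra\le C(S+e^{-\kappa c^2}),\qquad\E\la\mu,|v|\ra\le C(1+S).
\]
We add \eqref{dF3} and \eqref{dC3}, integrate in time and use \eqref{e4}. This yields
\[
\mathcal H(t)\le\mathcal H(0)+\frac{Cc^3}b\Big(\eps+\frac1n\Big)+Ce^{-\kappa c^2}+\frac{Cc}b\int_0^t\mathcal H ,
\]
and hence $\mathcal H(t)\le e^{Cc/b}(\delta+e^{-\kappa c^2})$. The theorem follows by taking for $c$ a large constant multiple of $\sqrt{\log(1/\delta)}$.\qed

\end{document}
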